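\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{assu}[theo]{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\ca}{\mathsf a}
\newcommand{\cn}{\mathsf N}

\title{The inviscid limit of the Navier-Stokes-Fourier system with no-slip and isothermal boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a viscous, heat-conducting ideal gas in an analytic domain of dimension two or three, with the no-slip condition and a prescribed wall temperature. The initial data do not depend on the dissipation parameter $\eps$ and are analytic only near the wall. We show that strong solutions exist for a time independent of $\eps$, and converge to the solution of the full Euler system at the optimal $L^2$ rate $\eps^{1/4}$. In $L^\infty$ they follow a Prandtl expansion in which the velocity, the temperature and the density all have layers of order one.
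\end{abstract}

\section{Introduction}

\subsection{The Navier-Stokes-Fourier system and the inviscid limit problem}

Let $\Omega$ be a bounded domain of $\mathbb R^d$, or a domain of a flat torus, with $d\in\{2,3\}$ and with a real-analytic boundary $\Gamma$. The state of the gas is $U=(\rho,u,\theta)$, and its pressure is $p=\rho\theta$. With $D_t=\p_t+u\cdot\nabla$, the equations are
\begin{equation}\label{NSF}
\begin{aligned}
\p_t\rho+\dv(\rho u)&=0,\\
\rho D_tu+\nabla p&=\eps\dv\Sigma,\\
\tfrac1{\gamma-1}\rho D_t\theta+p\dv u&=\eps\kappa\Delta\theta+\eps\,\Sigma:\nabla u .
\end{aligned}
\end{equation}
Here $\Sigma=\mu(\nabla u+\nabla u^T)+(\lambda-\mu)(\dv u)I$, so that $\dv\Sigma=\mu\Delta u+\lambda\nabla\dv u$. The constants satisfy $\gamma>1$, $\mu,\kappa>0$ and $\lambda\ge0$. On the wall we impose
\begin{equation}\label{BC}
u=0,\qquad \theta=\theta_w .
\end{equation}

\noindent\textbf{Notation.} Near the wall we write $x=y+sN(y)$, where $y\in\Gamma$, $s$ is the distance to $\Gamma$, and $N$ is the inner normal. The constants $c,C>0$ never depend on $\eps$.
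\medskip

For $\eps=0$, \eqref{NSF} is the full Euler system, and only $u\cdot N=0$ can be prescribed. Let $U^E$ be its solution. Boundary layer theory predicts that the other conditions are restored on the scale $Z=s/\sqrt\eps$, by a solution $U^P=(\rho^P,u^P,\theta^P)$, $w^P$ of
\begin{equation}\label{Pr}
\begin{gathered}
\rho^P\theta^P=p^E|_\Gamma,\qquad \p_t\rho^P+\dv_\Gamma(\rho^Pu^P)+\p_Z(\rho^Pw^P)=0,\\
\rho^PD^Pu^P+\nabla_\Gamma p^E=\mu\p_Z^2u^P,\qquad
\tfrac\gamma{\gamma-1}\rho^PD^P\theta^P-D^P(p^E|_\Gamma)=\kappa\p_Z^2\theta^P+\mu|\p_Zu^P|^2 .
\end{gathered}
\end{equation}
The field $u^P$ is tangent to $\Gamma$, and $D^P=\p_t+\nabla_{u^P}+w^P\p_Z$. The boundary conditions are $(u^P,w^P,\theta^P)=(0,0,\theta_w)$ at $Z=0$, and $U^P\to U^E|_\Gamma$ as $Z\to\infty$.

With a Navier slip condition the layer is weak, and the limit holds in Sobolev regularity. Masmoudi and Rousset \cite{MR} obtained uniform conormal estimates for incompressible fluids. Paddick \cite{Pad} and Wang, Xin and Yong \cite{WXY} treated isentropic gases, and Wang \cite{Wy} treated the full system in a setting where the thermal layer is weak as well.

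With the no-slip condition the layer is strong and may be unstable \cite{Gre}. For incompressible fluids, Sammartino and Caflisch \cite{SC} justified the limit for analytic data. Analyticity near the wall was later shown to suffice \cite{Mae,KVW,BNNT}. For gases, the closest result is that of Wang, Wang and Zhang \cite{WWZ}. It concerns the \emph{isentropic} system in a half-plane, with data that are analytic in the whole domain and satisfy viscous compatibility conditions of high order.

For \eqref{NSF}--\eqref{BC}, there are conditional criteria of Kato type \cite{WZ}, results for circularly symmetric flows \cite{LW}, studies of the layer equations \cite{LWY}, and a justification of the expansion for steady flows by Guo and Wang \cite{GW}. As far as we know, the unsteady problem without symmetry has remained open, even for analytic data. It differs from the isentropic one in an essential way. The pressure has no layer, so an isentropic density has none either and its gradient stays bounded. In \eqref{Pr}, the density has a layer of order one, and $\nabla\rho$ has size $\eps^{-1/2}$.

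\subsection{The conormal functional setting}

The growing layer displaces the outer flow and emits a sound wave, whose front leaves the wall at $t=0$. This front is in general not parallel to the wall, so we cannot expect uniform analyticity in $y$ at fixed $s$. In Section 3 we choose a normal coordinate $z$ in which the wall is $\{z=0\}$ and the front is $\{z=t\}$. Our conormal derivatives are
\[
\p_y\qquad\text{and}\qquad S=t\p_t+z\p_z ,
\]
which are tangent to both surfaces. For $0<t\le2$, $z\geq0$ and $n\ge1$, set
\[
\begin{gathered}
\ell=\sqrt{\eps t},\qquad \tau=t+\ell,\qquad m=(t-z)_++K\ell,\qquad \nu=\min(z,|z-t|+\ell),\\
W=(1+z)e^{3t},\qquad \omega_n=(1+nt)^{-1}.
\end{gathered}
\]
The constant $K\ge1$ is fixed in Section 5. For a function of $z$, we use the norms
\[
\|f\|_n=\ell^{-1/2}\Big\|\frac f{mW^n}\Big\|_{L^2(\mathbb R^+)},\qquad |f|_n=\Big\|\frac f{W^n}\Big\|_{L^\infty(\mathbb R^+)} .
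\]
The factor $\ell^{-1/2}$ gives norm of order one to a layer of width $\ell$. The weight $1/m$ expresses that the perturbation is small on and beyond the front. When $n\eps\le1$,
\begin{equation}\label{elem}
\omega_j\omega_l\le\omega_{j+l},\quad \tau\omega_n\le\frac2n,\quad n\ell^2\le2,\quad m\le C\min(\tau,|z-t|+\ell),\quad mz\le C\tau\nu .
\end{equation}

\subsection{Results and proof strategy}

\begin{assu}\label{A}
$U^E\in C^\infty([0,T_0]\times\overline\Omega)$ solves the Euler system, with $u^E\cdot N=0$ on $\Gamma$ and $\rho^E,\theta^E>0$. Its initial value $U_0$ extends analytically across $\Gamma$. The wall temperature $\theta_w(t,y)$ is analytic near $\{0\}\times\Gamma$. Finally, $u_0=0$ and $\theta_0=\theta_w(0,\cdot)$ on $\Gamma$.
\end{assu}

We solve \eqref{NSF}--\eqref{BC} with the same initial value $U_0$. A \emph{strong solution} has $\rho\in C([0,T];W^{1,6})$, $(u,\theta)\in L^6(0,T;W^{2,6})\cap W^{1,6}(0,T;L^6)$ and $\rho,\theta>0$.

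\begin{theo}[Uniform existence]\label{T1}
Under Assumption \ref{A}, there are $T,\eps_0>0$ such that, for $0<\eps\le\eps_0$, problem \eqref{NSF}--\eqref{BC} has a unique strong solution $U^\eps$ on $[0,T]$. The functions $u^\eps$, $(\rho^\eps)^{\pm1}$ and $(\theta^\eps)^{\pm1}$ are bounded independently of $\eps$.
\end{theo}

\begin{theo}[Inviscid limit]\label{T2}
For $0\le t\le T$,
\[
\|U^\eps-U^E\|_{L^2(\Omega)}+\|p^\eps-p^E\|_{L^\infty(\Omega)}\le C\eps^{1/4},\qquad |U^\eps-U^E|\le C\Big(1+\frac s{\sqrt\eps}\Big)^{-1/2}.
\]
Moreover, \eqref{Pr} has a solution, independent of $\eps$, such that
\begin{equation}\label{exp}
U^\eps-U^E-\big(U^P-U^E|_\Gamma\big)\big(t,y,s/\sqrt\eps\big)\longrightarrow0
\end{equation}
uniformly for $t\le T$ and $x$ near $\Gamma$. At any time at which $U^E$ does not satisfy \eqref{BC}, we have $\|U^\eps-U^E\|_{L^2}\ge c\eps^{1/4}$ for small $\eps$.
\end{theo}

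There is no smallness, symmetry or monotonicity hypothesis, and the only viscous compatibility condition is that of order zero. On $\Gamma$ at $t=0$, we have $\p_tu^E=-\nabla p_0/\rho_0$ and $\p_t\theta^E=-(\gamma-1)\theta_0\dv u_0$, so layers of order one do appear in general. In a periodic channel, for example, Assumption \ref{A} holds for analytic data that match \eqref{BC} and are symmetric under reflection in the walls. The theorems are local in time, and we give no rate in \eqref{exp}.

Both follow from a uniform estimate on an exponentially accurate solution near the wall. Write $[f]=\sup_y\|f\|_{L^2(0<s<4s_1)}$.

\begin{theo}[Uniform bounds near the wall]\label{T3}
There are $s_1,T_1>0$ and, for small $\eps$, a state $U^a$ on $[0,T_1]\times\{s<4s_1\}$ with the following properties. It has initial value $U_0$, satisfies \eqref{BC}, and solves \eqref{NSF} up to an error $R$ with
\[
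\|R(t)\|_{L^2}\le Ce^{-c/\eps}t^{-1/4}.
\]
The functions $u^a$, $(\rho^a)^{\pm1}$, $(\theta^a)^{\pm1}$ are uniformly bounded, and
\begin{gather}
[U^a-U^E]+[s\p_s(U^a-U^E)]+\|p^a-p^E\|_\infty\le C\eps^{1/4},\label{a1}\\
[\nabla U^a]\le C\eps^{-1/4},\qquad[\p_tU^a]\le Ct^{-1/4},\qquad \|\nabla(u^a,\theta^a)\|_\infty\le C\eps^{-3/4}.\label{a2}
\end{gather}
On space-time sets of diameter $h\le1$, the oscillation of $U^a$ is at most $C(\eps^{-1/4}h^{1/2}+h^{1/4})$. Finally, \eqref{exp} holds for $U^a$.
\end{theo}

The proof follows the scheme of \cite{Pad}. Conormal derivatives are estimated by the energy method, and normal derivatives are then read from the equations. For the density, one combines the normal derivative of the mass equation with the normal momentum equation. This removes the second derivative of the velocity and leaves a transport equation with damping $1/\eps$, a device that goes back to Matsumura and Nishida \cite{MN}.

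In \cite{Pad}, this equation bounds $\p_z\rho$. Here it bounds only $\sqrt{\eps t}\,\p_z\rho$, and with a loss in the number of conormal derivatives. The scheme still closes for two reasons. We choose the unknowns so that, at the wall, the pressure gradient and the normal viscous term occur only in one fixed linear combination. We also arrange that quantities estimated with a loss are only used on the lower-order factor of a product.

We apply the scheme to the terms of a power series in the distance to the corner $t=z=0$, and truncate at order $c/\eps$. Such series were used by Harabetian \cite{Har} for inviscid Riemann problems. The weighted Cauchy estimates are Nagumo's \cite{Nag}, and obtaining analyticity from a scaling parameter is the device of \cite{Ang}.

\medskip
\noindent\textbf{Organisation of the paper.} Section 2 deduces Theorems \ref{T1} and \ref{T2} from Theorem \ref{T3}. Section 3 rewrites the system near the wall, and Section 4 sets up the recursion. We estimate the conormal derivatives in Section 5, the normal derivatives of the velocity and temperature in Section 6, and that of the density in Section 7. Section 8 sums the series.

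\section{Proof of Theorems \ref{T1} and \ref{T2}}

We use two classical results.
\begin{itemize}
\item For fixed $\eps$, data $\rho_0\in W^{1,6}$, $(u_0,\theta_0)\in W^{5/3,6}$ that satisfy \eqref{BC}, with $\rho_0,\theta_0>0$, have a unique local strong solution. It persists while these norms, $1/\rho$ and $1/\theta$ stay bounded \cite{Kot}.
\item On a torus, smooth data with $\rho_0,\theta_0>0$ have smooth solutions on a time interval independent of $\eps\in[0,1]$, with uniform bounds \cite{Kaw}. By the energy estimate, these differ by $O(\eps)$ from the Euler solution.
\end{itemize}
Extend $U_0$ smoothly to a torus, and call $U^o$ the solution given by the second result. By finite speed of propagation for the Euler system, $U^o-U^E=O(\eps)$ on $\{s\ge s_1\}$ for short times. Let $(U^*,\mathcal O)$ stand for either $(U^a,\{s\le2s_1\})$ or $(U^o,\{s\ge s_1\})$.

Fix a small $T$. Let $T_\eps\in(0,T]$ be the largest time up to which the strong solution $U$ exists and satisfies, for both pairs,
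\begin{equation}\label{boot}
|U-U^*|\le\eps^{1/4}\ \text{ on }\mathcal O,\qquad|\nabla(u,\theta)|\le1/\eps\ \text{ on }\Omega .
\end{equation}
The constants below do not depend on $T$.

\medskip\noindent\emph{Step 1: localised $L^2$ estimate.} Denote differences $U-U^*$ by a tilde, and set $f=|\nabla\rho^*|+|\p_t(u^*,\theta^*)|$. For $U^o$, $f$ is bounded and $R=0$. By \eqref{boot} and \eqref{a2},
\[
|D_t\tilde\rho|\le C\big(|\nabla\tilde u|+\eps^{-1}|\tilde U|+f|\tilde u|+|R|\big),
\]
\[
|\rho D_t\tilde u+\nabla\tilde p-\eps\dv\tilde\Sigma|+\big|\tfrac1{\gamma-1}\rho D_t\tilde\theta-\eps\kappa\Delta\tilde\theta\big|\le C\big(|\nabla\tilde u|+\eps^{-1}|\tilde U|+f|\tilde\rho|+|R|\big).
\]
Choose a cut-off $\chi$, supported in $\{s<4s_1\}$ for $U^a$ and away from $\Gamma$ for $U^o$. Choose a smooth $\phi$ with $0\le\phi\le\phi_0$, such that $\phi=\phi_0$ on $\mathcal O$ and $\chi=1$ on the support of $\phi$. Here $\phi_0$ is the constant $c$ in the bound for $R$. The weight $\psi=\chi e^{\phi/\eps}$ satisfies $|\nabla\psi|\le C\psi/\eps+C$. Put
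\[
\mathcal E=\int\psi^2(\tilde\rho^2+\rho|\tilde u|^2+\rho\tilde\theta^2),\qquad\mathcal D=\eps\int\psi^2|\nabla(\tilde u,\tilde\theta)|^2 .
\]
Multiply the three equations by $\psi^2\tilde\rho$, $\psi^2\tilde u$, $\psi^2\tilde\theta$, and integrate the pressure and diffusion terms by parts. There are no boundary terms. Since $\tilde U$ is bounded, Young's inequality gives
\[
\mathcal E'+c\mathcal D\le\frac C\eps\mathcal E+Ct^{-1/2}+C\int\psi^2f|\tilde\rho|\,|(\tilde u,\tilde\theta)| .
\]
For $U^a$, the Sobolev inequality in $s$ bounds the last term by
\[
C[f]\,\mathcal E^{3/4}\big(\mathcal D/\eps+\mathcal E/\eps^2+1\big)^{1/4}\le\tfrac c2\mathcal D+C\big(\eps^{-1}+\eps^{-1/3}[f]^{4/3}\big)\mathcal E+C .
\]
By \eqref{a2}, $\int_0^T\eps^{-1/3}[f]^{4/3}\le C\eps^{-2/3}$. As $\mathcal E(0)=0$, we get, for small $T$ and $\eps$,
\begin{equation}\label{L2}
\|U-U^*\|_{L^2(\mathcal O)}^2\le Ce^{(CT-2\phi_0)/\eps+C\eps^{-2/3}}\le e^{-\phi_0/\eps}.
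\end{equation}

\medskip\noindent\emph{Step 2: a rough bound on strong norms.} Use the variables $(t,x)/\eps$, in which the dissipation parameter is $1$. The rescaled domains are uniformly smooth. By \eqref{boot} and Theorem \ref{T3}, $\rho$ oscillates by $O(\eps^{1/4})$ on unit space-time cubes. Hence the maximal $L^6$ regularity estimate for the Dirichlet problem \cite{Sol} holds for $\rho\p_t-\dv\Sigma$ and $\frac\rho{\gamma-1}\p_t-\kappa\Delta$, on time intervals of length $h\le1$, with a uniform constant.

By \eqref{boot}, the remaining terms of these two equations are bounded pointwise by $C(1+|\nabla\rho|)$, and
\[
\tfrac d{dt}\|\nabla\rho\|_{L^6}\le C\|\nabla\rho\|_{L^6}+C\|\nabla^2u\|_{L^6}.
\]
Let $\mathcal Y=\eps^{-1/2}+\|\nabla\rho\|_{L^6}+\|(u,\theta)\|_{W^{5/3,6}}$. On $I=[t_0,t_0+h]$ we obtain
\[
\|\nabla^2u\|_{L^6(I;L^6)}+\sup_I\|(u,\theta)\|_{W^{5/3,6}}\le C\mathcal Y(t_0)+Ch^{1/6}\sup_I\|\nabla\rho\|_{L^6}.
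\]
For a small fixed $h$, these give $\sup_I\mathcal Y\le C\mathcal Y(t_0)$. We iterate and return to the original variables. The strong norms of $U$, and hence the $C^{1/6}$ norms of $\rho$ and $\nabla(u,\theta)$, are at most $\eps^{-C}e^{CT/\eps}$.

\medskip\noindent\emph{Step 3: conclusion.} For $T$ small, interpolation with \eqref{L2} gives $|U-U^*|\le e^{-c_1/\eps}$ on $\mathcal O$, with $c_1$ independent of $T$. Compare $\nabla(u,\theta)$ with difference quotients of step $h=e^{-c_1/2\eps}$. This yields
\[
|\nabla(u,\theta)|\le C\eps^{-3/4}+Ch+\eps^{-C}e^{CT/\eps}h^{1/6}\le1/(2\eps)
\]
for $T$ and $\eps$ small. Both inequalities in \eqref{boot} are improved, and Step 2 allows continuation. Thus $T_\eps=T$, which proves Theorem \ref{T1}.

Since $U^\eps-U^*$ is exponentially small, the upper bounds in Theorem \ref{T2} and \eqref{exp} follow from Theorem \ref{T3}. For the pointwise decay, apply the Sobolev inequality on $(s/2,s)$ and use \eqref{a1}. If $U^E(t)$ violates \eqref{BC} on an open part of $\Gamma$, the oscillation bound shows that $|U^a-U^E|\ge c$ in a layer of width $c\sqrt\eps$ above a smaller part. This gives the lower bound. \qed

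\section{Preliminary properties of the system near the wall}

\subsection{Coordinates and unknowns}

The Cauchy--Kovalevskaya solution of the Euler system with data $U_0$ has the same Taylor series at $t=0$ as $U^E$. Its normal velocity therefore vanishes on $\Gamma$, and it equals $U^E$ by local uniqueness. So $U^E$ is analytic near $\{0\}\times\Gamma$.

Let $c_s=\sqrt{\gamma\theta^E}$, and let $\alpha(y)=1/(\rho_0c_s^2)$, evaluated at $t=0$ on $\Gamma$. Solve $|\nabla z_0|^2=\alpha(y)\rho_0(x)$ with $z_0=0$ on $\Gamma$ and $z_0>0$ inside, and invert this as $s=\Phi_0(y,z_0)$. Let $s=\Psi(t,y)$ be the acoustic characteristic surface of $U^E$ that leaves $\Gamma$ at $t=0$. Both functions are analytic, and $\Psi-\Phi_0(y,t)=O(t^2)$. We define $z$ by
\[
s=\Phi_0(y,z)+\frac zt\big(\Psi(t,y)-\Phi_0(y,t)\big).
\]
This is an analytic change of variables. Set
\[
\mathbf e=\frac{\nabla z}{|\nabla z|},\qquad b^E=(\p_t+u^E\cdot\nabla)z,\qquad\beta=\frac{|\nabla z|^2}{\alpha\rho^E}.
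\]
On $z=0$, $|\nabla z|c_s/\beta$ equals $1$ at $t=0$, so we can write it as $1+t\,\tilde a(t,y)$ with $\tilde a$ analytic. Put
\[
\tilde c=c_s\big(1+(t-z)\tilde a\big),\qquad g_1=|\nabla z|\,\tilde c,\qquad g_2=|\nabla z|\,c_s^2/\tilde c .
\]
These choices give
\begin{equation}\label{geo}
\beta=1\text{ on }t=0,\qquad b^E=0,\ \ g_2=\beta\text{ on }z=0,\qquad g_1=g_2=1-b^E\text{ on }z=t .
\end{equation}

Let $\Pi$ be the orthogonal projection onto $\mathbf e^\perp$. Define $\pi,\vt,w$ and $v\in T_y\Gamma$ by
\[
p=p^E(1+\pi),\qquad\theta=\theta^E(1+\vt),\qquad u=u^E+\frac{\tilde c}\gamma w\,\mathbf e+\Pi v .
\]
Our unknown is $V=(r,w,\vt,v)$, with $r=\pi-\vt$. We also use
\[
V^p=(w,\vt,v),\qquad V^\flat=\big(r-\tfrac1\gamma w,\ \vt-\tfrac{\gamma-1}\gamma w,\ v\big),\qquad\varrho=\log\frac\rho{\rho^E}=\log\frac{1+\pi}{1+\vt}.
\]
The conditions on $V$ are $V=0$ at $t=0$, and $w=0$, $\vt=\theta_w/\theta^E-1$, $v=-u^E$ at $z=0$. These boundary values vanish at $t=0$.

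We now replace $(t,z,\eps)$ by $(\sigma t,\sigma z,\sigma\eps)$, and treat $\sigma$ as a parameter. It is given a small fixed value in Section 8. We work in a chart of $\Gamma$, with an analytic frame of $T\Gamma$. The letter $\ca$ denotes any analytic function of $(\sigma t,y,\sigma z)$, and $\cn$ any analytic function of $(\sigma t,y,\sigma z,V)$, near $\sigma=0$, $V=0$.

\subsection{Structure of the equations}

With $(a_1,a_2,a_3)=\alpha(y)\,(\mu+\lambda,(\gamma-1)\kappa,\mu)$, define
\[
LV=\begin{pmatrix}r_t+\frac1\gamma w_z\\ w_t+\pi_z-\eps a_1w_{zz}\\ \vt_t+\frac{\gamma-1}\gamma w_z-\eps a_2\vt_{zz}\\ v_t-\eps a_3v_{zz}\end{pmatrix},\qquad G=tLV-SV .
\]
The components of $G$ contain no time derivative:
\begin{equation}\label{G}
\begin{aligned}
G_1&=-zr_z+\tfrac1\gamma tw_z,&G_2&=-zw_z+t\pi_z-\eps ta_1w_{zz},\\
G_3&=-z\vt_z+\tfrac{\gamma-1}\gamma tw_z-\eps ta_2\vt_{zz},\qquad&G_4&=-zv_z-\eps ta_3v_{zz}.
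\end{aligned}
\end{equation}

\begin{lemma}\label{form}
System \eqref{NSF} is equivalent to $LV=F:=F^0+\eps\p_zF^1$. The first component of $F^1$ is zero, and the others are sums of terms $\sigma\ca V^p$ and $\sigma\ca\,\p_yV^p$. The components of $F^0$ are finite sums of the following terms:
\begin{enumerate}
\item[(i)] $\sigma\ca$ times one of $zV^\flat_z$, $(z-t)w_z$, $\eps t\vt_{zz}$, $\eps tv_{zz}$, $G_2$, $\sigma z(z-t)\pi_z$, the last two occurring only in the equation for $w$;
\item[(ii)] $\sigma\cn$ times one of $V$, $\p_yV$, $\eps\p_y^2V$;
\item[(iii)] $\cn V$ times one of $V_t$, $w_z$, $\sigma zV_z$;
\item[(iv)] $\cn\,wV_z$;
\item[(v)] $\eps\ca XX'$, where $X,X'$ are among $\sigma$, $\sigma V^p$, $\sigma\p_yV^p$, $w_z$, $v_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the mass equation as $D_t\log\rho+\dv u=0$, and divide the other two equations by $\rho^E$ and $p^E/(\gamma-1)$. Subtract the Euler equations, and split the momentum equation along $\mathbf e$ and $\mathbf e^\perp$. The coefficient of $\p_z$ in $D_t$ is
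\[
b=b^E+g_1w/\gamma .
\]
The pressure gradient is linear in $\pi$, and the diffusion terms are linear in $V^p$. The diffusion terms with one normal derivative are put in $\eps\p_zF^1$. Viscous heating and the diffusion of $U^E$ are of type (v). The factors $\rho/\rho^E-1$ and $\pi$, the difference $\varrho-r=O(V^2)$, and $b-b^E$ produce (iii) and (iv). All remaining terms without $\p_t$ or $\p_z$ are of type (ii) or (v).

What is left is $LV+E$, where
\[
\begin{aligned}
E_1&=b^E\big(r-\tfrac1\gamma w\big)_z+\tfrac1\gamma(g_1-1+b^E)w_z,\\
E_2&=b^Ew_z+(g_2-1)\pi_z-(\beta-1)\eps a_1w_{zz},\\
E_3&=b^E\big(\vt-\tfrac{\gamma-1}\gamma w\big)_z+\tfrac{\gamma-1}\gamma(g_1-1+b^E)w_z-(\beta-1)\eps a_2\vt_{zz},\\
E_4&=b^Ev_z-(\beta-1)\eps a_3v_{zz}.
\end{aligned}
\]
By \eqref{geo}, $b^E=\sigma z\ca$, $g_1-1+b^E=\sigma(z-t)\ca$ and $\beta-1=\sigma t\ca_0$. So $E_1,E_3,E_4$ are of type (i). In $E_2$, we use $G_2$ to eliminate $w_{zz}$:
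\[
E_2=(b^E+\sigma z\ca_0)(w-\pi)_z+\big(g_2-1+b^E+\sigma(z-t)\ca_0\big)\pi_z+\sigma\ca_0G_2 .
\]
The function $w-\pi$ is a combination of components of $V^\flat$. By \eqref{geo}, the coefficient of $\pi_z$ vanishes on $z=t$ and on $z=0$, so it has the form $\sigma^2z(z-t)\ca$.
\end{proof}

We will also use the mass equation in two other forms. The first is
\begin{equation}\label{mass}
\varrho_t+\tfrac1\gamma w_z=B:=-b\varrho_z-\tfrac1\gamma(g_1-1)w_z+\sigma\cn V+\sigma\cn\,\p_yV .
\end{equation}
For the second, let $J$ be the Jacobian of the coordinates and $u^y=u\cdot\nabla y$. Set $Q=J(\rho-\rho^E)$ and $Q'=J(\rho u^y-\rho^Eu^{E,y})$, which have the form $\cn V$. Integrating the conservative equation from the wall gives
\begin{equation}\label{cons}
\tfrac1\gamma J\rho g_1w=-b^EQ-\int_0^z\big(Q_t+\sigma\p_y\cdot Q'\big)\,dz' .
\end{equation}

\subsection{Cauchy and Sobolev inequalities}

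Scale the chart so that all coefficients are holomorphic on a neighbourhood of the complex ball $|y|\le1$, with $|\arg a_i|\le\pi/8$ there. We let $t$ be complex while $\xi=z/t\ge0$ stays real, and work on the set where
\[
\delta:=\min\big(1-|y|,\ 1-\tfrac8\pi|\arg t|,\ 2-|t|\big)>0 .
\]
\emph{Holomorphic} means holomorphic in $(t,y)$ with values in $L^2_{loc}(d\xi)$. At fixed $\xi$, $S$ is $t\p_t$. On each ray $\arg t=\text{const}$, rotating $(t,z)$ gives the same system in real variables, with the $a_i$ and the sources multiplied by a unit complex number. Then $|\arg a_i|\le\pi/4$. All weights and norms refer to these real variables.

Let $\mathsf w$ be a product of fixed powers of $t,z,\ell,\tau,m,\omega_n$, and let $q\le4n$. For holomorphic $f$,
\begin{equation}\label{Cau}
\|\mathsf wf\|_n\le\delta^{-q}\ \text{ everywhere}\quad\Longrightarrow\quad\|\mathsf wSf\|_n+\|\mathsf w\p_yf\|_n\le Cn\,\delta^{-q-1},
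\end{equation}
and the same holds for $|\cdot|_n$. Indeed, on discs of radius $c\delta/n$ in $y$ or $\log t$, the quantities $\delta^{-q}$, $W^n$, $m$ and $\mathsf w$ vary by bounded factors, and Cauchy's formula applies.

Let $\varpi=m^{-1}W^{-n}$, with $n\eps\le1$. By \eqref{elem}, $\ell|\p_z\log\varpi|\le C\sqrt n$. The one-dimensional Sobolev inequality therefore gives
\begin{equation}\label{Sob}
|f/m|_n^2\le C\|f\|_n\big(\|\ell f_z\|_n+\sqrt n\,\|f\|_n\big).
\end{equation}

\section{Proof of Theorem \ref{T3}, part I: the recursion}

We look for a formal solution $V=\sum_{n\ge1}\sigma^nV_n$. A subscript $n$ denotes the coefficient of $\sigma^n$. Each term in Lemma \ref{form} contains a factor $\sigma$ or is at least quadratic in $V$. So $F_n$ depends only on $V_1,\dots,V_{n-1}$, and $V_n$ is defined by
\[
LV_n=F_n,
\]
with zero initial data and the $n$-th coefficients of the boundary values.

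\begin{propo}\label{main}
There are $c_0\in(0,1]$ and $C$ such that, for $1\le n\le n_\eps:=\lfloor c_0/\eps\rfloor$, the term $V_n$ is holomorphic and satisfies the following bounds. We omit the subscript $n$ on the functions, and $\Xi_n=x_n\delta^{2-4n}\omega_n$ with $x_n\le C^n$.
\begin{enumerate}
\item[(A)] $\|f\|_n\le\Xi_n/n$ for $f$ among
\[
nV,\ SV,\ \p_yV,\ \eps\p_y^2V,\ G,\ \sqrt n\,\ell V^p_z,\ \ell^2\p_yV_z^p,\ (|z-t|+\ell)w_z,\ zV_z^\flat,\ \nu V_z,\ \ell^2\vt_{zz},\ \ell^2v_{zz}.
\]
\item[(B)] $|f|_n\le\Xi_n/n$ for $f$ among
\[
V/m,\quad\eps\p_yV/m,\quad\ell\p_yV^p/m,\quad\ell\vt_z/m,\quad\ell v_z/m,\quad w/(\nu+\ell).
\]
\item[(C)] $\|f\|_n\le\Xi_n$ for $f$ among $\ell V_z$, $\ell\varrho_z$, $\eps\ell\p_yV_z$, $\eps\ell z\varrho_{zz}$, $\ell^3w_{zz}/\tau$.
\item[(D)] $|f|_n\le\Xi_n$ for $f$ among $\dfrac{tw}{\tau z}$ and $\dfrac{\ell^{3/2}w_z}{m\tau^{1/2}}$.
\end{enumerate}
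\end{propo}

The bounds (C) and (D) lose one power of $n$ compared with (A) and (B). We argue by induction. Let $x_n$ be the best constant in (A)--(D). For a large fixed $C_*$, set
\begin{equation}\label{An}
\mathcal A_n=\sum_{k\ge0}\ \sum_{\substack{1\le n_i<n\\ n_1+\dots+n_k\le n}}C_*^{\,1+k+n-\sum n_i}\,x_{n_1}\cdots x_{n_k}.
\end{equation}
We write $f\lesssim_jg$ for $f\le C\mathcal A_n\delta^{4-4n-j}g$. Sections 4 to 7 prove that $x_n\le C\mathcal A_n$.

This is enough. The series $\mathcal X=\sum x_n\sigma^n$ is then dominated, coefficient by coefficient, by the solution of
\[
\mathcal X=\frac C{1-C_*\mathcal X}\Big(\frac{C_*^2\sigma}{1-C_*\sigma}+C_*^3\mathcal X^2\Big),\qquad\mathcal X(0)=0 .
\]
This solution is analytic near $\sigma=0$ by the implicit function theorem, so $x_n\le C^n$.

\begin{lemma}\label{source}
We have
\[
\|tF_n^0\|_n\lesssim_0\frac1{n^2},\qquad\|F_n^1\|_n+\|t\eps\p_zF_n^1\|_n\lesssim_0\frac{\omega_n}n .
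\]
In particular, $\|tF_n\|_n\lesssim_0\omega_n/n$.
\end{lemma}

\begin{proof}
Expand $\ca$ and $\cn$ in Taylor series. The coefficient of $\sigma^j$ times $k$ components of $V$ is bounded by $C^{1+j+k}W^j$. Each monomial of $F_n$ is such a coefficient, times $k$ factors built from $V_{n_1},\dots,V_{n_k}$, with indices as in \eqref{An}.

We use $\|fg\|_{j+l}\le|f|_j\|g\|_l$, together with
\[
\frac{\omega_j}j\,\frac{\omega_l}l\le\frac{2\omega_{j+l}}{j+l},\qquad\text{and}\qquad\omega_j\,\frac{\omega_l}l\le\frac{2\omega_{j+l}}{j+l}\quad\text{if }j\le l .
\]
Raising an index from $\sum n_i$ to $n$ costs at most $C^{n-\sum n_i}$. The total power of $1/\delta$ is $\sum(4n_i-2)\le4n-4$, because either $k\ge2$ or $\sum n_i<n$. The factors $V$ coming from $\cn$ are estimated by (B), since $m\le C$.

The bounds on $F^1$ follow from (A). For $F^0$, we show that $t$ times each term is bounded by $\tau\omega_n/n$, which is at most $2/n^2$ by \eqref{elem}.

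\emph{Terms (i) and (ii).} These are covered by (A), using $|z(z-t)|\le CW\nu$.

\emph{Terms (iii).} Write $V=m\cdot(V/m)$ and use (B). The functions $mw_z$ and $mzV_z/\tau$ are controlled by (A) and \eqref{elem}. So is $tmV_t/\tau=(mSV-mzV_z)/\tau$.

\emph{Terms (iv).} Consider $tw_j\,\p_zV_l$. If $j\le l$, then (B) and (D) give
\[
|w_j|\le\Xi_jW^j\min(\tau z/t,m)\le C\,\Xi_jW^j\,\tau\nu/t ,
\]
and we use (A) for $\nu\p_zV_l$. If $j>l$, we use (B) for $w_j/(\nu+\ell)$, and (A), (C) for $(\nu+\ell)\p_zV_l$. In both cases the weaker bound falls on the lower index.

\emph{Terms (v).} We estimate $(\ell X)(\ell X')$. If $X=X'=\sigma$, we use $\|\ell^2\|_2\le C$, and the polynomial loss in $n$ is absorbed in $C_*^n$. If only $X$ is $\sigma$, we use (A) and $\ell\le\tau$. Otherwise, if $X\ne w_z$, we use (B) for $\ell X/m$, (A) for $\ell X'$, and $m\le C\tau$. For $\ell^2w_zw_z$, (D) gives $|\ell^2\p_zw_j/m|_j\le\tau\Xi_j$. We apply this to the factor of lower index, and (A) to $mw_z$ for the other.
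\end{proof}

From now until the end of Section 7, we fix $n\le n_\eps$ and drop the subscript $n$ on functions.

\section{Proof of Theorem \ref{T3}, part II: conormal energy estimates}

\begin{propo}\label{energy}
The function $V$ is holomorphic, and
\[
\|V\|_n\lesssim_0\frac{\omega_n}{n^2},\qquad\|SV\|_n+\|\p_yV\|_n+\|G\|_n\lesssim_1\frac{\omega_n}n,\qquad\|\ell V_z^p\|_n\lesssim_1\frac{\omega_n}{n^{3/2}} .
\]
\end{propo}

\begin{proof}
The boundary values of $\vt$ and $v$ are $t^nh(y)$ and $t^nh'(y)$, with $|h|+|h'|\le C^n$. We lift them by
\[
V^b=t^ne^{-z/\ell}(-h,0,h,h').
\]
This has $w=\pi=0$. Since $t/m\le C(1+z/\ell)$, the norms of $V^b$, of its derivatives by $S$, $z\p_z$, $\ell\p_z$, $\p_y$, and of $tLV^b$ are at most $C^n$. After subtracting $V^b$, we may assume that $V^p=0$ at $z=0$.

Use the Hermitian form $\gamma|r|^2+|w|^2+\frac\gamma{\gamma-1}|\vt|^2+|v|^2$. The first-order part of $L$ is then $\p_t+A\p_z$, where $A$ is constant and symmetric, with eigenvalues $0,\pm1$. The boundary term vanishes because $w=0$. Below, $\|\cdot\|$ is the $L^2(\mathbb R^+)$ norm.

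The weight $\varpi=m^{-1}W^{-n}$ satisfies
\[
\p_t\log\varpi+|\p_z\log\varpi|\le-2n-\frac{K\ell}{2tm},\qquad\eps|\p_z\log\varpi|^2\le2c_0n+\frac{2\ell}{Ktm}.
\]
The first quantity comes from the hyperbolic part. The second comes from integrating the diffusion terms and $\eps\p_zF^1$ by parts. We fix $K$ large and $c_0$ small, so that the first absorbs the second. Multiplying the equation by $\varpi^2V$ then gives
\begin{equation}\label{ee}
\frac d{dt}\|\varpi V\|^2+2n\|\varpi V\|^2+c\eps\|\varpi V_z^p\|^2\le C\|\varpi V\|\,\|\varpi F^0\|+C\eps\|\varpi F^1\|^2 .
\end{equation}
To start from $t=0$, first replace $m$ by $m+\eta$ and then let $\eta\to0$.

This estimate yields existence and uniqueness by the Galerkin method, and holomorphic dependence on the parameters. In particular, consider the problem with viscosity $\eps/\eta$ and source $\eta F(\eta t,y,\eta z)$. Its solution is holomorphic in $(\eta,y)$ for $\eta$ near $1$, and equals $V(\eta t,y,\eta z)$ for real $\eta$. Hence $V$ is holomorphic in the sense of Section 3.3.

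Along a ray, $\delta$ is nonincreasing in $t$, and $\omega_n(t')\le\omega_n(t)(1+n(t-t'))$ for $t'\le t$. By Lemma \ref{source} and \eqref{ee},
\[
\|\varpi V(t)\|\lesssim_0\frac1{n^2}\int_0^te^{-n(t-t')}\frac{\ell(t')^{1/2}}{t'}\,dt'+\frac1n\Big(\eps\int_0^te^{-2n(t-t')}(\ell\omega_n^2)(t')\,dt'\Big)^{1/2}\lesssim_0\frac{\ell^{1/2}\omega_n}{n^2},
\]
where we used $\eps\le1/n$. The bounds on $SV$ and $\p_yV$ follow from \eqref{Cau}, and $G=tF-SV$.

Finally, $t\frac d{dt}\|\varpi V\|^2=\int(S+1)|\varpi V|^2$ and $|S\log\varpi|\le Cn$. Multiplying \eqref{ee} by $t/\ell$ gives
\[
c\|\ell V_z^p\|_n^2\le C\|V\|_n\big(\|tF^0\|_n+\|SV\|_n+n\|V\|_n\big)+C\ell^2\|F^1\|_n^2 .
\]
Since $n\ell^2\le2$, this proves the last bound.
\end{proof}

By \eqref{Cau}, $n\eps\le1$ and $n\ell^2\le2$, we also have $\|\eps\p_y^2V\|_n+\|\ell^2\p_yV^p_z\|_n\lesssim_2\omega_n/n$.

\section{Proof of Theorem \ref{T3}, part III: normal derivatives of the velocity and temperature}

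At fixed $t$, \eqref{G} is a system of ordinary differential equations in $z$, and its left-hand side $G$ is now under control.

\begin{lemma}\label{ode}
Let $D$ be a constant diagonal matrix with $\operatorname{Re}D\ge c$ and $|D|\le C$, and let $M(z)$ be real symmetric. Let $0\le\zeta(z)\le1$ be such that $\zeta^2M$ vanishes at $z=0$ and $|\p_z(\zeta^2M)|\le C$. If $\|Y\|_n<\infty$ and $Y\in H^1_{loc}(0,\infty)$, then
\[
\|\zeta\ell^2Y_z\|_n\le C\|\zeta(MY-\ell^2DY_z)\|_n+C\sqrt n\,\|\ell Y\|_n .
\]
\end{lemma}

\begin{proof}
Multiply $MY-\ell^2DY_z$ by $\zeta^2\varpi^2\ell^2Y_z$ and take the real part. By symmetry of $M$,
\[
\operatorname{Re}\int\zeta^2\varpi^2\ell^2\langle MY,Y_z\rangle=-\frac{\ell^2}2\int\varpi^2\langle\p_z(\zeta^2M)Y,Y\rangle-\ell^2\int\varpi^2(\p_z\log\varpi)\,\zeta^2\langle MY,Y\rangle .
\]
The boundary terms are $O(z|\varpi Y|^2)$, so they vanish along sequences tending to $0$ and to $\infty$. The first term on the right is at most $C\ell\|\ell Y\|_n^2$. The second is at most $C\ell\sqrt n\,\|\ell Y\|_n\|\zeta MY\|_n$. Write $MY=(MY-\ell^2DY_z)+\ell^2DY_z$ and use Young's inequality.
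\end{proof}

\begin{propo}\label{normal}
The functions $\ell^2v_{zz}$, $\ell^2\vt_{zz}$, $(|z-t|+\ell)w_z$, $zV_z^\flat$ and $\nu V_z$ have norm $\|\cdot\|_n\lesssim_1\omega_n/n$.
\end{propo}

\begin{proof}
Call a function \emph{controlled} if it satisfies this bound. By Proposition \ref{energy}, $G$ and $\sqrt n\,\ell V_z^p$ are controlled. The equations \eqref{G} show that $V^p_z\in H^1_{loc}(0,\infty)$.

Apply Lemma \ref{ode} to the equation for $G_4$, with $Y=v_z$, $M=-z$ and $\zeta=1$. It shows that $\ell^2v_{zz}$ is controlled, and then so is $zv_z$.

Next, eliminate $r_z$ by forming $zG_2+tG_1$:
\begin{equation}\label{I}
\Big(\frac{t^2}\gamma-z^2\Big)w_z+tz\vt_z=\ell^2a_1zw_{zz}+zG_2+tG_1=:(z+t)H_1 .
\end{equation}
Divide this by $z$, and multiply the equation for $G_3$ by $\gamma/(\gamma-1)$. We get a system for $Y=(w_z,\vt_z)$ with
\[
M=\begin{pmatrix}\frac{t^2}{\gamma z}-z&t\\ t&-\frac{\gamma z}{\gamma-1}\end{pmatrix},\qquad D=\operatorname{diag}\Big(a_1,\frac{\gamma a_2}{\gamma-1}\Big).
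\]
Take $\zeta=z/(z+t)$. Then $\zeta^2M$ satisfies the hypotheses of Lemma \ref{ode}, and $|\zeta(MY-\ell^2DY_z)|\le C|G|$. So $\zeta\ell^2w_{zz}$ and $\zeta\ell^2\vt_{zz}$ are controlled, and hence so is $H_1$.

We now remove the factor $\zeta$ for the temperature. For $z\le t/(2\sqrt\gamma)$, solve \eqref{I} for $w_z$ and substitute in the equation for $G_3$:
\[
-z\varphi\,\vt_z-\ell^2a_2\vt_{zz}=O(|G|+|H_1|),\qquad\varphi=1+\frac{(\gamma-1)t^2}{t^2-\gamma z^2}.
\]
Let $\chi(z/t)$ be a cut-off supported in this region and equal to $1$ near $z=0$. Since $1-\chi\le C\zeta$, the function $-\chi z\varphi\vt_z-\ell^2a_2\vt_{zz}$ is controlled on $\mathbb R^+$. Lemma \ref{ode}, with $M=-\chi z\varphi$ and with $1$ in place of $\zeta$, shows that $\ell^2\vt_{zz}$ is controlled.

Adding $t$ times the equation for $G_3$ to \eqref{I} gives
\[
(t^2-z^2)w_z=(z+t)H_1+t\big(G_3+\ell^2a_2\vt_{zz}\big),
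\]
so $(z-t)w_z$ is controlled. The identities
\[
z\big(r-\tfrac1\gamma w\big)_z=\tfrac1\gamma(t-z)w_z-G_1,\qquad z\big(\vt-\tfrac{\gamma-1}\gamma w\big)_z=\tfrac{\gamma-1}\gamma(t-z)w_z-G_3-\ell^2a_2\vt_{zz}
\]
show that $zV_z^\flat$ is controlled. Finally, $\nu|V_z|\le Cz|V^\flat_z|+C(|z-t|+\ell)|w_z|$.
\end{proof}

This completes (A).

\section{Proof of Theorem \ref{T3}, part IV: normal derivative of the density}

\subsection{The damped equation}

\begin{propo}\label{dens}
The bounds (C) hold. More precisely,
\[
\|\ell\varrho_z\|_n+\|\ell V_z\|_n+\|\ell^3w_{zz}/\tau\|_n\lesssim_1\omega_n,\qquad\|\eps\ell\p_yV_z\|_n+\|\eps\ell z\varrho_{zz}\|_n\lesssim_2\omega_n .
\]
\end{propo}

\begin{proof}
As in \cite{Pad}, we differentiate \eqref{mass} in $z$, multiply by $\gamma\eps a_1$, and eliminate $\eps a_1w_{zz}$ with the second component of $LV=F$. Calling this component of the source $F_{(2)}$, we get, in the sense of distributions,
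\begin{equation}\label{damp}
\gamma\eps a_1\,\p_t\varrho_z+\varrho_z=H:=(\varrho-r)_z-\vt_z-w_t+F_{(2)}+\gamma\eps a_1B_z .
\end{equation}
We claim that
\begin{equation}\label{Hb}
\|\ell H\|_n\lesssim_1\frac\tau t\,\omega_n .
\end{equation}
The term $\ell\vt_z$ is bounded by Proposition \ref{energy}, and $\ell F_{(2)}$ by Lemma \ref{source}. For $w_t$, use (A) in the identity
\[
\ell w_t=\frac\ell t\big(Sw-(z-t)w_z\big)-\ell w_z .
\]

The terms $(\varrho-r)_z$ and $B_z$ involve only indices smaller than $n$. We expand them as in Lemma \ref{source}. Now only $\omega_j\omega_l\le\omega_{j+l}$ is needed, so the weaker bounds (C) and (D) may be used on every factor.
\begin{itemize}
\item $\ell(\varrho-r)_z$ has the form $\cn V\,\ell V_z$. Use (B) and (C).
\item $\eps\ell b\varrho_{zz}=(b/z)\,\eps\ell z\varrho_{zz}$. By (D), $b/z$ costs a factor $\tau/t$. The other factor is in (C).
\item $\eps\ell b_z\varrho_z$. By (D), $\eps|\p_zw_j|\le\Xi_jW^jm(\tau\ell)^{1/2}/t\le C\,\Xi_jW^j\tau/t$. The other factor is in (C).
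\item $\eps\ell(g_1-1)w_{zz}$. Here $g_1-1=O(\sigma)$, and $\eps\ell w_{zz}=(\tau/t)\,\ell^3w_{zz}/\tau$.
\item The other terms are $\sigma\cn$ times one of $\eps\ell V$, $\eps\ell\p_yV$, $\eps\ell V_z$, $\eps\ell\p_yV_z$, $(\eps\p_yV)(\ell V_z)$. These are covered by (A), (B) and (C).
\end{itemize}
This proves \eqref{Hb}.

At fixed $z$, the weight $\varpi$ decreases in time, and $\operatorname{Re}(1/a_1)\ge c$. Since $\varrho=0$ at $t=0$, Duhamel's formula for \eqref{damp} gives
\[
\|\varpi\varrho_z(t)\|_{L^2}\lesssim_1\frac1\eps\int_0^te^{-c(t-t')/\eps}\Big(\ell(t')^{-1/2}+\frac{\ell(t')^{1/2}}{t'}\Big)\omega_n(t')\,dt'\lesssim_1\ell^{-1/2}\omega_n .
\]
For the last inequality, use $\omega_n(t')\le\omega_n(t)(1+(t-t')/\eps)$. When $t\le\eps$, the integral is at most $C\ell^{1/2}\omega_n$, and $\ell\le\eps$. When $t\ge\eps$, split it at $t/2$.

This is the bound on $\ell\varrho_z$. The bound on $\ell r_z$, and hence on $\ell V_z$, follows from the first item above. The equation for $G_2$ gives
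\[
\ell^2a_1w_{zz}=t(\pi-w)_z-(z-t)w_z-G_2,
\]
so $\|\ell^2w_{zz}\|_n\lesssim_1(\tau/\ell)\omega_n$. The bound on $\eps\ell\p_yV_z$ follows from \eqref{Cau} and $n\eps\le1$. Finally,
\[
\eps\ell z\varrho_{zz}=\eps\ell S\varrho_z-\frac{t\ell}{\gamma a_1}(H-\varrho_z),
\]
and we conclude with \eqref{Cau} and \eqref{Hb}.
\end{proof}

\subsection{$L^\infty$ estimates}

Apply \eqref{Sob} to $V$, $V^p$, $\ell(\vt,v)_z$ and $\ell w_z$. The previous three propositions give
\[
\begin{gathered}
|V/m|_n\lesssim_1\frac{\omega_n}n,\qquad|V^p/m|_n\lesssim_1\frac{\omega_n}{n^{7/4}},\\
|\ell(\vt,v)_z/m|_n\lesssim_1\frac{\omega_n}n,\qquad|\ell w_z/m|_n\lesssim_1\Big(\frac\tau\ell\Big)^{1/2}\omega_n .
\end{gathered}
\]
By \eqref{Cau}, the first two imply the bounds on $\eps\p_yV/m$ and $\ell\p_yV^p/m$. Since $w=0$ at the wall and $W$ increases with $z$,
\[
|w|\le\sqrt{z\ell}\,W^n\|mw_z\|_n .
\]
As $\min(\sqrt{z\ell},m)\le C(\nu+\ell)$, this completes (B).

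It remains to bound $w/z$, for which we use \eqref{cons} at order $n$. By (B), which is now known for indices up to $n$, we have $|Q|_n+|Q'|_n\lesssim_1\tau\omega_n/n$. Moreover,
\[
t\int_0^zQ_t\,dz'=\int_0^z(SQ+Q)\,dz'-zQ .
\]
By \eqref{Cau}, the right-hand side of \eqref{cons}, divided by $z$, has norm $|\cdot|_n\lesssim_2\tau\omega_n/t$. The left-hand side is a nonvanishing function of $y$ times $w_n$, plus terms of the form $\cn w$ with lower indices. These are bounded by (B) and (D). Thus (D) holds.

We have shown that $x_n\le C\mathcal A_n$, and Proposition \ref{main} is proved. \qed

\section{Proof of Theorem \ref{T3}, part V: conclusion}

\subsection{Summation}

For $n>n_\eps$, let $V_n$ be the lifting $V^b$ of Section 5. It satisfies the bounds used in Lemma \ref{source}, with a constant $C^n$. The proof of that lemma, with polynomial losses in $n$, then gives $\|tF_n\|_n+\|tLV_n\|_n\le C^n$ for all $n$.

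Restrict to real $t,z\le1$ and real $|y|\le1/2$, where $\delta\geq1/2$ and $W\le2e^3$. Finitely many such charts cover $\Gamma$. The $V_n$ are real there, and they agree on overlaps because the recursion does not depend on the chart.

Fix $\sigma>0$ so small that all our series are dominated by $C\sum2^{-n}$, and that $V=\sum\sigma^nV_n$ is small in $L^\infty$. This $V$ takes the initial and boundary values exactly. Its error is
\[
\sum_{n>n_\eps}\sigma^n(LV_n-F_n),
\]
whose $L^2_z$ norm is at most $C2^{-n_\eps}\tau\ell^{1/2}/t\le Ce^{-c/\eps}t^{-1/4}$. Let $U^a$ be the corresponding state. As $\sigma$ is fixed, undoing the scaling only changes constants.

Uniformly in $y$, and with norms in $L^2(0<z<1)$, Proposition \ref{main} gives
\begin{equation}\label{sum}
\begin{gathered}
\|V\|+\|SV\|+\|G\|\le C\tau\ell^{1/2},\qquad\|w_z\|+\|zV_z\|\le C\ell^{1/2},\\
\|V_z\|\le C\tau\ell^{-1/2},\qquad\|V_t\|\le C\frac\tau t\ell^{1/2},\\
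|V|+|\p_yV|\le C\tau,\qquad|V_z^p|\le C(\tau/\ell)^{3/2}.
\end{gathered}
\end{equation}
For $zV_z$ we used $z|V_z|\le Cz|V_z^\flat|+Cz|w_z|$. For $V_t$ we used $tV_t=SV-zV_z$ and $z\le|z-t|+t$.

These bounds give \eqref{a2} and the first two terms of \eqref{a1}. They also give the oscillation bound: to compare two times at distance $h$, average over an interval of length $h$ in $z$.

For the pressure, $|\pi|\le C\tau\le C\eps$ when $t\le\eps$. When $t\ge\eps$, we use
\[
t(\pi-\eps a_1w_z)_z=G_2+zw_z .
\]
It shows that $\pi-\eps a_1w_z$ is $O(\ell^{1/2})$ in $H^1_z$. Since $\eps|w_z|\le C\eps^{1/4}$, we get $|\pi|\le C\eps^{1/4}$.

\subsection{The boundary layer profile}

Set $Z=z/\sqrt\eps$ and $\hat w=w/\sqrt\eps$. The following facts hold for $V$ and for each $V_n$, locally in $t>0$ and $Z\geq0$.
\begin{itemize}
\item $V$ and $\hat w$ are bounded in $H^1_Z$.
\item $\vt$ and $v$ are bounded in $H^2_Z$.
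\item By \eqref{Cau}, so are their derivatives by $S$ and $\p_y$.
\item $\pi\to0$ and $w\to0$ uniformly.
\end{itemize}
Since $t\p_t=S-Z\p_Z$, along subsequences $V$ and $\hat w$ converge locally uniformly, and $\vt_Z,v_Z$ converge in $L^2_{loc}$.

We can now pass to the limit in the equations for $r_n$, $\vt_n$ and $v_n$. The terms (i) and (ii) converge weakly, and $\eps\p_zF^1\to0$. Each term (iii) or (iv) is a uniformly convergent factor times a weakly convergent one, as $wV_z=\hat wV_Z$. Among the terms (v), only those quadratic in $v_Z$ survive. In the limit $r_n=-\vt_n$, and
\[
\tfrac1\gamma\p_Z\hat w_n=\p_t\vt_n+f_n,\qquad\gamma\p_t\vt_n-a_2\p_Z^2\vt_n=f_n',\qquad\p_tv_n-a_3\p_Z^2v_n=f_n'' .
\]
The sources $f_n,f_n',f_n''$ are determined by the limits of lower index.

The boundary values are prescribed, and the $L^2_Z$ norm of $(\vt_n,v_n)$ tends to $0$ as $t\to0$. By uniqueness for the heat equation and induction on $n$, the limits do not depend on the subsequence. Hence each $V_n$ converges, and so does $V$ by dominated convergence.

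By \eqref{sum}, $|V|\le C\min(t+\sqrt\eps,Z^{-1/2})$, so the convergence of $V$ is uniform in $(t,y,Z)$. For bounded $Z$, the variables $z/\sqrt\eps$ and $s/\sqrt\eps$ are proportional up to $o(1)$. Let $U^P$ be the limit of $U^a$ in the variable $s/\sqrt\eps$, and $w^P$ that of $u^a\cdot N/\sqrt\eps$. Then \eqref{exp} holds for $U^a$.

Finally, write the mass, tangential momentum and temperature equations of \eqref{NSF} in this variable. The same convergences allow us to pass to the limit in them. As $p^a\to p^E|_\Gamma$ in the layer, the limit is \eqref{Pr}. Theorem \ref{T3} is proved. \qed

\begin{thebibliography}{99}\small
\bibitem{Ang} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).
\bibitem{BNNT} C. Bardos, Trinh T. Nguyen, Toan T. Nguyen, E. S. Titi, The inviscid limit for the 2d Navier-Stokes equations in bounded domains, arXiv:2111.14782.
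\bibitem{Gre} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{GW} Y. Guo, Y. Wang, Validity of Prandtl expansion for steady compressible Navier-Stokes-Fourier flows, arXiv:2501.13360.
\bibitem{Har} E. Harabetian, A convergent series expansion for hyperbolic systems of conservation laws, \emph{Trans. Amer. Math. Soc.} 294 (1986).
\bibitem{Kaw} S. Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, thesis, Kyoto University, 1983.
\bibitem{Kot} M. Kotschote, Strong solutions to the compressible non-isothermal Navier-Stokes equations, \emph{Adv. Math. Sci. Appl.} 22 (2012).
\bibitem{KVW} I. Kukavica, V. Vicol, F. Wang, The inviscid limit for the Navier-Stokes equations with data analytic only near the boundary, \emph{Arch. Ration. Mech. Anal.} 237 (2020).
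\bibitem{LW} C.-J. Liu, Y.-G. Wang, Stability of boundary layers for the nonisentropic compressible circularly symmetric 2D flow, \emph{SIAM J. Math. Anal.} 46 (2014).
\bibitem{LWY} C.-J. Liu, Y.-G. Wang, T. Yang, Study of boundary layers in compressible non-isentropic flows, \emph{Methods Appl. Anal.} 28 (2021).
\bibitem{Mae} Y. Maekawa, On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane, \emph{Comm. Pure Appl. Math.} 67 (2014).
\bibitem{MR} N. Masmoudi, F. Rousset, Uniform regularity for the Navier-Stokes equation with Navier boundary condition, \emph{Arch. Ration. Mech. Anal.} 203 (2012).
\bibitem{MN} A. Matsumura, T. Nishida, Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids, \emph{Comm. Math. Phys.} 89 (1983).
\bibitem{Nag} M. Nagumo, \"Uber das Anfangswertproblem partieller Differentialgleichungen, \emph{Japan. J. Math.} 18 (1942).
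\bibitem{Pad} M. Paddick, The strong inviscid limit of the isentropic compressible Navier-Stokes equations with Navier boundary conditions, \emph{Discrete Contin. Dyn. Syst.} 36 (2016).
\bibitem{SC} M. Sammartino, R. E. Caflisch, Zero viscosity limit for analytic solutions of the Navier-Stokes equation on a half-space, I and II, \emph{Comm. Math. Phys.} 192 (1998).
\bibitem{Sol} V. A. Solonnikov, On boundary value problems for linear parabolic systems of differential equations of general form, \emph{Proc. Steklov Inst. Math.} 83 (1965).
\bibitem{WWZ} C. Wang, Y. Wang, Z. Zhang, Zero-viscosity limit of the compressible Navier-Stokes equations in the analytic setting, arXiv:2305.09393.
\bibitem{Wy} Y. Wang, Uniform regularity and vanishing dissipation limit for the full compressible Navier-Stokes system in three dimensional bounded domain, \emph{Arch. Ration. Mech. Anal.} 221 (2016).
\bibitem{WXY} Y. Wang, Z. Xin, Y. Yong, Uniform regularity and vanishing viscosity limit for the compressible Navier-Stokes with general Navier-slip boundary conditions in three-dimensional domains, \emph{SIAM J. Math. Anal.} 47 (2015).
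\bibitem{WZ} Y.-G. Wang, S.-Y. Zhu, On the vanishing dissipation limit for the full Navier-Stokes-Fourier system with non-slip condition, \emph{J. Math. Fluid Mech.} 20 (2018).
\end{thebibliography}

\end{document}
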